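\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{{\bf 1}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Proof}[1]{\noindent{\bf Proof of #1.}\ }
\newcommand{\Qed}{\hfill$\blacksquare$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcounter{dfn}
\newenvironment{dfn}[1]{\medskip\refstepcounter{dfn}\noindent
 {\bf Definition \arabic{dfn}} (#1)\\}{\medskip}
\newenvironment{thm}[1]{\medskip\noindent{\bf Theorem} (#1)\\ \it}{\medskip}

\title{On aperiodic multiple translational tilings\\ by convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
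\maketitle

\begin{abstract}
By the theorem of Venkov and McMullen, a convex body that tiles space by
translation also tiles with a lattice, and whether it tiles can be read off
from its faces. We show that nothing of this kind holds for multiple tilings
of a given level. In every dimension $d\ge16$ we construct a convex polytope
with integer vertices which tiles $\RR^d$ by translation at some level $k$,
and at no lower level, but has no periodic tiling at level $k$. It does not
even tile at that level with a finite union of translated lattices. In each
of these dimensions it is undecidable whether a given convex polytope tiles
at a given level. Our polytopes are zonotopes whose generators lie in two
hyperplanes. We also prove that, in any dimension, the multiple tilings of
all other zonotopes are finite unions of translated lattices.
\end{abstract}

\section{Introduction}

The subject of this paper is the amount of order that convexity imposes on a
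multiple tiling.

\begin{dfn}{Tiling at level $k$}
Let $P\subset\RR^d$ be a polytope and $\Lambda\subset\RR^d$ a locally finite
multiset. We call $P+\Lambda$ a \underline{tiling at level $k$}, where $k$ is
a positive integer, if $\sum_{\lambda\in\Lambda}\one_P(x-\lambda)=k$ for
almost every $x$.
\end{dfn}

\begin{dfn}{Quasi-periodicity}
A multiset is \underline{quasi-periodic} if it is a finite union, with
multiplicities added, of translates of $d$-dimensional lattices. The lattices
need not be commensurable. In particular every multiset with $d$ independent
periods is quasi-periodic.
\end{dfn}

\begin{dfn}{Zonotopes}
The \underline{zonotope} with non-zero \underline{generators}
$v_1,\dots,v_n$ is the convex polytope $[0,v_1]+\dots+[0,v_n]$. It is
\underline{two-flat} if the generators lie in the union of two hyperplanes
through $0$.
\end{dfn}

At level $1$ convex tiles are well understood. Venkov \cite{V} and McMullen
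\cite{M} characterized them by a finite condition on their faces and showed
that they all tile with a lattice. The results known at higher levels point
the same way. Kolountzakis \cite{K} proved that every multiple tiling by a
convex polygon other than a parallelogram is quasi-periodic, and Liu \cite{L}
improved this to periodic. Gravin, Robins and Shiryaev \cite{GRS} showed that
a convex multiple tile and its facets are centrally symmetric, so in $\RR^3$
it is a zonotope. Gravin, Kolountzakis, Robins and Shiryaev \cite{GKRS} proved
that in $\RR^3$ only two-flat zonotopes have tilings that are not
quasi-periodic. Their exceptional tilings are obtained by modifying a periodic
tiling of the same level.

Without convexity the situation is different. A finite set that tiles $\ZZ^2$
with a set of translates, at any level, also does so periodically
\cite{Bh,GT3}. But Greenfeld and Tao found aperiodic tiles in high dimension
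\cite{GT1} and proved undecidability \cite{GT2}, and both results have now been
brought down to dimension three \cite{O,DL}. Those tiles are far from convex,
as they have to be at level $1$.

We consider two problems: (a) if a convex polytope tiles at level $k$, must it
tile at level $k$ periodically, or at least quasi-periodically, and (b) can one
decide whether it tiles at level $k$?
{\em Our main result (Theorems \ref{th:main} and \ref{th:undec}) is that both
answers are negative in every dimension $d\ge16$.}

In \S\ref{sec:fourier} we derive the constraints that a zonotope puts on the
Fourier Transform of its set of translates. They give at once the extension to
zonotopes of all dimensions of the theorems of \cite{K} and \cite{GKRS}
(Theorem \ref{th:twoflat}), and so tell us where to look for an aperiodic
example.

In \S\ref{sec:puzzle} we turn a set of Wang tiles into a puzzle about three
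sequences, which has no periodic solution. The idea of a $p$-adic puzzle, and
of indexing a Wang tiling by the valuations at two primes, is due to Greenfeld
and Tao \cite{GT1,GT2}. Each direction in such a puzzle will cost us two
dimensions, so we give a version with only three directions.

In \S\ref{sec:progressions} we express the puzzle by tiling equations in
$\ZZ^4$ that involve nothing but arithmetic progressions. Encoding a puzzle in
the product of $\ZZ^2$ and a finite group goes back to \cite{GT1}. A finite
group of bounded rank was used in \cite{O} and then in \cite{DL}, and our
general plan (distinct primes, active symbols, auxiliary variables that
exclude constant solutions) is in the spirit of that encoding.

In \S\ref{sec:zonotope}, which is the main step, we show that any such system
of equations is enforced by a single zonotope, with arbitrary real
translations allowed. The conclusions are drawn in \S\ref{sec:application}.

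\medskip\noindent{\bf Notation.}\\
1. We use $\ft f(\xi)=\int e^{-2\pi i\inner\xi x}f(x)\,dx$. The
\underline{spectrum} $\spec\nu$ of a tempered distribution $\nu$ is the support
of $\ft\nu$.\\
2. We write $\delta_\Lambda=\sum_{\lambda\in\Lambda}\delta_\lambda$, and regard
bounded functions on $\ZZ^r$ as measures on $\RR^r$.\\
3. The volume of $P$ is $|P|$, the standard basis vectors are $e_1,e_2,\dots$,
and $\ZZ'=\ZZ\setminus\{0\}$. The $p$-adic integers and valuation are $\ZZ_p$
and $v_p$.

\section{The Fourier Transform of a tiling by a zonotope}\label{sec:fourier}

\subsection{General}

If $P+\Lambda$ is a tiling at level $k$ then $\Lambda$ has density $k/|P|$, and
$\delta_\Lambda$ is translation bounded: its mass in unit balls is bounded.

Let $\nu$ be a translation bounded measure and $\psi$ a finite measure of
compact support. If $\psi*\nu=0$ then $\ft\psi$ vanishes on $\spec\nu$. We need
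a partial converse.

\begin{lemma}\label{lm:synthesis}
If $\spec\nu\subseteq X$, where $X$ is a locally finite union of affine
subspaces, and $\ft\psi=0$ on $X$, then $\psi*\nu=0$.
\end{lemma}
\Proof{Lemma \ref{lm:synthesis}}
A finite union of affine subspaces is a set of spectral synthesis
\cite[\S7.5]{R}. That is, $g*f=0$ whenever $f$ is bounded with spectrum in the
set, and $g\in L^1$ has $\ft g=0$ on the set. Apply this to $f=\phi*\nu$ and
$g=\phi*\psi$, where $\ft\phi$ is any smooth function of compact support. We
get $\ft\phi^{\,2}\ft\psi\,\ft\nu=0$ for all such $\phi$.
\Qed

\subsection{Flags}

Let $P$ be a $d$-dimensional zonotope. If $V$ is a subspace spanned by
generators, let $P_V$ be the zonotope generated by all the generators in $V$,
and let $\mu_V$ be the Lebesgue measure of $V$ restricted to $P_V$. Thus
$\mu_{\{0\}}=\delta_0$.

\begin{dfn}{Flags and their steps}
A \underline{flag} is a chain $V_0\subset V_1\subset\dots\subset V_n=\RR^d$,
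$n\ge1$, of subspaces spanned by generators, with $\dim V_i=\dim V_{i-1}+1$.
Its $i$-th \underline{step} $\tau_i$ is the sum of the generators in
$V_i\setminus V_{i-1}$, taken with the signs that put all of them on the same
side of $V_{i-1}$.
\end{dfn}

The step $\tau_i$ is defined up to sign. It is the translation between the two
facets of $P_{V_i}$ parallel to $V_{i-1}$, both of which are translates of
$P_{V_{i-1}}$. The next lemma is the argument used for pairs of edges in
\cite{K} and for quadruples of edges in \cite{GRS,GKRS}.

\begin{lemma}\label{lm:flag}
Let $P+\Lambda$ be a multiple tiling and $\zeta\in\spec\delta_\Lambda$. For
every flag, either $\ft{\mu_{V_0}}(\zeta)=0$ or $\inner\zeta{\tau_i}\in\ZZ$ for
some $i$.
\end{lemma}
\Proof{Lemma \ref{lm:flag}}
Suppose that $\nu$ is a measure with locally finite support and that
$\mu_{V_i}*\nu$ is a constant, possibly zero. Differentiate in a direction
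$w\in V_i\setminus V_{i-1}$. We get $\sum_F\inner w{n_F}\,\mu_F*\nu=0$, where $F$
runs over the facets of $P_{V_i}$, with outer normals $n_F$ and surface measures
$\mu_F$. Non-parallel facets contribute mutually singular measures, so the two
facets parallel to $V_{i-1}$ must cancel each other:
$\mu_{V_{i-1}}*(\delta_{\tau_i}-\delta_0)*\nu=0$. Starting from
$\one_P*\delta_\Lambda=k$ and descending, we obtain
\[
\mu_{V_0}*(\delta_{\tau_1}-\delta_0)*\dots*(\delta_{\tau_n}-\delta_0)
*\delta_\Lambda=0 ,
\]
and the lemma follows.
\Qed

The Fourier Transform of arc-length on $[0,v]$ vanishes at $\zeta$ exactly when
$\inner\zeta v\in\ZZ'$. Hence that of a parallelepiped vanishes exactly when
this happens for one of its edges.

\subsection{Zonotopes that are not two-flat}

We use the following result of \cite{K}, in the form in which it is stated in
\cite[\S5]{GKRS}.

\begin{thm}{Kolountzakis}
Let $\Lambda\subset\RR^d$ be a multiset for which $\delta_\Lambda$ is
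translation bounded. If $\spec\delta_\Lambda$ is discrete, with $O(R^d)$ points
in the ball of radius $R$ about $0$, then $\Lambda$ is quasi-periodic.
\end{thm}

\begin{theorem}\label{th:twoflat}
If a zonotope in $\RR^d$ is not two-flat, then all its multiple tilings are
quasi-periodic.
\end{theorem}
\Proof{Theorem \ref{th:twoflat}}
Apply Lemma \ref{lm:flag} to the flags with $V_0=\{0\}$. It shows that
$\spec\delta_\Lambda$ lies in finitely many groups
$\{\zeta:\inner\zeta\tau\in\ZZ\text{ for all }\tau\in T\}$, where $T$ consists of
one step from each such flag. It is enough to show that each $T$ spans $\RR^d$,
for then these groups are discrete.

Suppose that $u\ne0$ is orthogonal to $T$, and call a generator oblique if it
is not orthogonal to $u$. The oblique generators span $\RR^d$, because the
zonotope is not two-flat. Let $V\neq\{0\}$ be any subspace spanned by oblique
generators, and let $C$ be the zonotope generated by the oblique generators in
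$V$, translated so that its center is $0$. If $c_F$ is the center of the facet
$F$ of $C$, the divergence theorem gives
$\sum_F|F|\,c_F\otimes n_F=|C|\,{\rm Id}_V$. So the $c_F$ span $V$, and
$\inner u{c_F}\ne0$ for some $F$. The subspace $V'$ parallel to $F$ is again
spanned by oblique generators. The step from $V'$ to $V$ differs from $2c_F$ by
generators orthogonal to $u$, so it is not orthogonal to $u$.

Descending in this way from $V=\RR^d$ we get a flag with $V_0=\{0\}$ and no
step orthogonal to $u$, a contradiction.
\Qed

\section{A puzzle for three sequences}\label{sec:puzzle}

Wang tiles are unit squares with colored sides. A finite set $W$ of them tiles
the plane if copies can be placed at all points of $\ZZ^2$ with matching colors.

\begin{thm}{Berger \cite{Be}}
No algorithm decides whether a finite set of Wang tiles tiles the plane.
\end{thm}

Fix a non-empty set $W$ of Wang tiles. For $p\in\{5,7\}$, a
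\underline{$p$-label} is a pair $(\epsilon,c)$ with $\epsilon\in\ZZ/2\ZZ$ and
$c\in(\ZZ/p^2\ZZ)^\times$. We distinguish the following types of triples of
$p$-labels, where $\{i,j,l\}=\{1,2,3\}$.
\begin{itemize}
\item[$E$:] $\epsilon_1=\epsilon_2=\epsilon_3$ and $c_1+c_2+c_3=0$;
\item[$S_l$:] $\epsilon_i=\epsilon_j\ne\epsilon_l$ and $c_i+c_j+pc_l=0$;
\item[$J$:] $\epsilon_i=\epsilon_j$ and $c_i+c_j=0$ for some $i\ne j$.
\end{itemize}
The label of a non-zero $z\in\ZZ_p$ is $(v_p(z)\bmod2,\ zp^{-v_p(z)}\bmod p^2)$.
If $z_1+z_2+z_3=0$, the two smallest valuations are equal. It follows that the
three labels have type $E$ exactly when all valuations are equal, and type $S_l$
exactly when $v_p(z_l)$ exceeds the other two by $1$. In the remaining cases
they have type $J$.

\begin{dfn}{The puzzle}
A \underline{symbol} consists of a \underline{clock} $h\in\ZZ/35\ZZ$, a
$5$-label, a $7$-label and a tile $T\in W$. We require, for $p=5,7$, that if
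$p\nmid h$ then the $p$-label is $(0,c)$ with $c\equiv h\pmod p$. A triple of
symbols is \underline{admissible} if:
\begin{itemize}
\item[(i)] the clocks add up to $0$;
\item[(ii)] the $5$-labels have one of the above types, and so do the $7$-labels;
\item[(iii)] if these two types are $(E,E)$ then $T_1=T_2=T_3$; if they are
$(S_3,E)$ then $T_3$ fits to the right of $T_1$; if they are $(E,S_3)$ then $T_3$
fits above $T_1$.
\end{itemize}
A \underline{solution} of the puzzle consists of three sequences of symbols
$f_1,f_2,f_3$, indexed by $\ZZ$, such that $(f_1(x_1),f_2(x_2),f_3(x_3))$ is
admissible whenever $x_1+x_2+x_3=0$, and the clock of $f_1$ takes both values
$0$ and $1$.
\end{dfn}

\begin{theorem}\label{th:puzzle}
The puzzle has a solution if and only if $W$ tiles the plane. In every
solution the clock of $f_1$ has period $35$, but $f_1$ is not periodic.
\end{theorem}
\Proof{Theorem \ref{th:puzzle}}
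Let $T(n,n')$ be a Wang tiling. For $p=5,7$ choose
$\omega_{p,1},\omega_{p,2},\omega_{p,3}\in p\ZZ_p\setminus\ZZ$ with sum $0$. Let
$f_i(x)$ have clock $x$, the labels of $x-\omega_{5,i}$ and $x-\omega_{7,i}$, and
the tile $T(v_5(x-\omega_{5,i}),v_7(x-\omega_{7,i}))$. This is a solution.

Conversely, take any solution. By (i) the clock of $f_i(x)$ is
$\kappa x+\gamma_i$ with $\sum\gamma_i=0$. Since the clock of $f_1$ takes the
values $0$ and $1$, $\kappa$ is a unit modulo $35$.

Fix $p$. For integers $\omega_1,\omega_2,\omega_3$ with sum $0$, and an integer
$\kappa$ prime to $p$, consider the statement
\[
(H_n)\qquad\text{the $p$-label of $f_i(\omega_i+p^nx)$ is $(n,\kappa x)$, for
all $i$ and all $x$ prime to $p$.}
\]
Let $(H_n')$ be the same statement with the second entry prescribed only modulo
$p$. The clocks show that $(H_0')$ holds for suitable $\omega_i$ and $\kappa$.

\smallskip\noindent
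\underline{Step 1:} $(H_n')$ implies $(H_n)$, after changing $\kappa$ by a
multiple of $p$ and the $\omega_i$ by multiples of $p^{n+1}$.

Write the second entry as $\kappa x+p\,d_i(x)$ with $d_i(x)\in\ZZ/p\ZZ$. If
$x_1+x_2+x_3=0$ and all $x_i$ are prime to $p$, only type $E$ is possible, so
$\sum d_i(x_i)=0$. Hence, for $i\ne j$,
\[
d_i(x+h)-d_i(x)=d_j(y+h)-d_j(y)
\]
whenever $x,\ x+h,\ y,\ y+h,\ x+y+h$ are prime to $p$. Any two values of $x$ can
be compared with a common $y$, as this excludes at most four residues of $y$ and
$p\ge5$. So the difference depends on $h$ alone. It is additive in $h$, because
$x$ can be chosen with $x,\ x+h,\ x+h+h'$ prime to $p$. Therefore
$d_i(x)=\theta x+\theta_i$, and $\sum\theta_i=0$. Choose integers
$t_i\equiv\theta_i/\kappa\pmod p$ with sum $0$. The second entry equals
$(\kappa+p\theta)(x+pt_i)$, which proves Step 1.

\smallskip\noindent
\underline{Step 2:} $(H_n)$ implies $(H_{n+1}')$ with the same $\kappa$ and
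$\omega_i$.

Let $y$ be prime to $p$ and let $(\epsilon,c)$ be the label of
$f_l(\omega_l+p^{n+1}y)$. Choose $x$ prime to $p$ with
$\kappa x\not\equiv\pm c\pmod p$. The label $(\epsilon,c)$ occurs in an
admissible triple together with $(n,\kappa x)$ and $(n,-\kappa x-p\kappa y)$.
The only possible type is $S_l$. So $\epsilon=n+1$ and
$c\equiv\kappa y\pmod p$.

\smallskip
Alternating the two steps, we obtain in the limit $\omega_{p,i}\in\ZZ_p$ with
sum $0$, and units $\kappa_n$, all congruent modulo $p$, such that
\begin{equation}\label{labels}
\text{the $p$-label of $f_i(x)$ is }\bigl(n,\ \kappa_np^{-n}(x-\omega_{p,i})\bigr)
\quad\text{when }v_p(x-\omega_{p,i})=n .
\end{equation}
Given $h\ne0$, pick $x$ with $v_5(x-\omega_{5,1})=v_5(h)+1$. Then $f_1(x)$ and
$f_1(x+h)$ have different $5$-labels. So $f_1$ is not periodic.

For $n,n'\ge0$ let $X_i(n,n')$ be the set of $x\in\ZZ$ with
$v_5(x-\omega_{5,i})=n$ and $v_7(x-\omega_{7,i})=n'$. Given $x,x'\in X_i(n,n')$,
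the Chinese Remainder Theorem provides $y\in X_j(n,n')$ such that $-x-y$ and
$-x'-y$ are in $X_l(n,n')$. By \eqref{labels} both triples have types $(E,E)$.
So one tile $T(n,n')$ appears in $f_i$ throughout $X_i(n,n')$, for $i=1,2,3$.

There are also $x_1\in X_1(n,n')$, $x_2\in X_2(n,n')$ and $x_3\in X_3(n+1,n')$
with sum $0$. They have types $(S_3,E)$, so $T(n+1,n')$ fits to the right of
$T(n,n')$. In the same way $T(n,n'+1)$ fits above $T(n,n')$. Thus $W$ tiles a
quadrant and, by compactness, the plane.
\Qed

\section{Tiling with arithmetic progressions}\label{sec:progressions}

\subsection{Systems of progressions}

A \underline{progression} is a pair $(u,n)$ with $u\in\ZZ^r\setminus\{0\}$ and
$n\ge1$. Its measure is
$\pi_{u,n}=\delta_0+\delta_u+\dots+\delta_{(n-1)u}$, and the zero-set of
$\ft{\pi_{u,n}}$ is
\[
Z(u,n)=\{\xi\in\RR^r:\ n\inner\xi u\in\ZZ,\ \inner\xi u\notin\ZZ\}.
\]

\begin{dfn}{Systems and their solutions}
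A \underline{system} in $\ZZ^r$ consists of an odd integer $N\ge7$, a primitive
vector $o\in\ZZ^r$, and finite families $\PP_1,\dots,\PP_m$ of progressions
$(u,n)$ with $n$ odd. In each family the vectors $u$ are pairwise non-parallel,
and one member has $u=o$ and $n\mid N$. Put $Z_j=\bigcap_{(u,n)\in\PP_j}Z(u,n)$.

A set $A\subseteq\ZZ^r$ is a \underline{strong solution} if
$\one_A=1/N+\sum_j\phi_j$, where $\phi_j$ is a bounded function on $\ZZ^r$ with
$\pi_{u,n}*\phi_j=0$ for all $(u,n)\in\PP_j$. It is a \underline{weak solution}
if
\[
\pi_{o,N}*\delta_A=\delta_{\ZZ^r}\qquad\text{and}\qquad
\spec\delta_A\subseteq\ZZ^r\cup\bigcup_jZ_j .
\]
\end{dfn}

We write the points of $\ZZ^4$ as $(x,g)$ with $x,g\in\ZZ^2$. The
\underline{fiber} of $A\subseteq\ZZ^4$ over $x$ is
$A_x=\{g\in\{0,\dots,N-1\}^2:(x,g)\in A\}$.

\begin{theorem}\label{th:encoding}
From $W$ one can compute a system of six families in $\ZZ^4$, a positive integer
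$K$, and a map $\Phi$ from fibers to triples of symbols, with these properties.
\begin{itemize}
\item[(a)] If the puzzle has a solution, then the system has a strong solution.
\item[(b)] For every weak solution $A$ there is a solution of the puzzle such that
\[
\Phi(A_{Kx})=\bigl(f_1(x_1),f_2(x_2),f_3(-x_1-x_2)\bigr),\qquad x\in\ZZ^2 .
\]
\end{itemize}
\end{theorem}

\subsection{The six families}

Take distinct primes $q_0,\dots,q_5>7$, each larger than the number of triples
of symbols. Put $N=q_0\cdots q_5$ and $K=q_1q_2q_3$. Fix a positive multiple $L$
of $35$ with $L\equiv1\pmod{2N}$.

A \underline{$j$-slope} is a non-zero residue modulo $q_j$. Fix a map from the
$0$-slopes onto the admissible triples and, for $j=1,2,3$, a map from the
$j$-slopes onto the symbols. We say that a slope codes its image. A $0$-slope
$\sigma$ \underline{conflicts} with a $j$-slope $\sigma'$ in two cases:
\begin{itemize}
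\item $j\in\{1,2,3\}$, and $\sigma'$ does not code the $j$-th symbol of the
triple coded by $\sigma$;
\item $j\in\{4,5\}$, $\sigma'=1$, and the first symbol of that triple has a clock
different from $j-4$.
\end{itemize}
Let $S$ consist of those $s\in\{0,\dots,N-1\}$ which are non-zero modulo at most
one of the six primes, and of those which are non-zero modulo exactly two
primes $q_0,q_j$, with the two residues in conflict.

Put $o=e_3$, $o'=e_4$ and $w=Ke_1$. Put $w_1=e_2$, $w_2=e_1$, $w_3=e_1-e_2$, so
that $x_j$ is constant along $w_j$, where $x_3=-x_1-x_2$. The families, numbered
here from $0$ to $5$, are
\begin{align*}
\PP_0&=\{(o,q_0),\ (o',q_0)\},\\
\PP_j&=\{(o,q_j),\ (o',q_j),\ (o+w_j,q_j)\},\qquad j=1,2,3,\\
\PP_4&=\{(o,q_4q_5),\ (o',q_4q_5)\}\cup
 \{(w+\gamma(o+o'),\,Lq_4q_5):\ 0\le\gamma<q_4q_5\},\\
\PP_5&=\{(o',N)\}\cup\{(o+so',N):\ s\in S\}.
\end{align*}
They form a system.

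\medskip
\Proof{Theorem \ref{th:encoding}(a)}
Take a solution of the puzzle. We define slopes $\sigma_j(x)$ and integers
$c_j(x)$ for $x\in\ZZ^2$. Let $\sigma_0(x)$ code the triple at $x$. For
$j=1,2,3$ let $\sigma_j(x)$ be the least slope that codes $f_j(x_j)$. Put $c_j=0$
for $j\le3$. For $j=4,5$ pick an integer $r_j$ at which $f_1$ has clock $j-4$,
let $\rho\in\{0,\dots,L-1\}$ be the residue of $x_1-r_j$ modulo $L$, and put
\[
(\sigma_j(x),c_j(x))=(1,x_1)\ \text{ if }\rho=0,\qquad
(\sigma_j(x),c_j(x))=(-1,\rho)\ \text{ if }\rho\ne0 .
\]
Since $35\mid L$, the slope $\sigma_0(x)$ never conflicts with $\sigma_j(x)$.

Let $A$ be the set of $(x,g)$ that satisfy the six congruences
$g_2-\sigma_j(x)g_1\equiv c_j(x)\pmod{q_j}$. Write the indicator function of the
$j$-th congruence as $1/q_j+\psi_j$. Expanding the product of the six we get
$\one_A=1/N+\phi_0+\dots+\phi_5$, where $\phi_j$ is a multiple of $\psi_j$ for
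$j\le3$, $\phi_4$ is a combination of $\psi_4$ and $\psi_5$, and $\phi_5$ is a
combination of products of two or more different $\psi_j$.

Each $\psi_j$ has sum zero along $(o,q_j)$ and $(o',q_j)$, and along
$(o+so',q_j)$ unless $s\equiv\sigma_j(x)\pmod{q_j}$. For $j=1,2,3$ it is
invariant under $w_j$. This settles $\phi_0,\dots,\phi_3$.

By the Chinese Remainder Theorem, the sum of a product of the $\psi_j$ along a
progression of $\PP_5$ factors over the primes. Two of the factors could be
non-zero only if $\sigma_0(x)$ conflicted with some $\sigma_j(x)$. This settles
$\phi_5$.

It remains to sum $\psi_j$, $j=4,5$, over the points
$(x,g)+i(w+\gamma(o+o'))$, where $i$ runs independently modulo $L$ and modulo
$q_4q_5$. Note that $K$ is prime to both moduli. For one residue of $i$ modulo
$L$ we have $\rho=0$. The congruence then reads $g_2-g_1\equiv x_1+iK$, so these
terms add up to zero. For the other terms fix $i$ modulo $q_4q_5$. The congruence
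reads $g_1+g_2+2i\gamma\equiv\rho$, and $\rho$ runs from $1$ to $L-1$, which is a
multiple of $q_j$. So these terms add up to zero as well.
\Qed

\Proof{Theorem \ref{th:encoding}(b)}
Let $A$ be a weak solution. By Lemma \ref{lm:synthesis} it has the periods $No$
and $No'$. Every fiber has $N$ points. For $\chi\in(N^{-1}\ZZ/\ZZ)^2$ put
\[
F_\chi(x)=\sum_{g\in A_x}e^{-2\pi i\inner\chi g}.
\]
The function $F_\chi(x)e^{2\pi i\inner\chi g}$ is a finite combination of
translates of $\one_A$. Its spectrum $\Sigma_\chi$ therefore consists of points
$\xi\in\spec\delta_A$ with $(\xi_3,\xi_4)\equiv\chi$ modulo $\ZZ^2$.

Let $\chi\ne0$, so that $\Sigma_\chi\subseteq\bigcup Z_j$. We read off the
following from the families. The set $\Sigma_\chi$ is empty, and $F_\chi=0$,
unless $\chi_1\ne0$ and $\chi_2\ne0$. It meets $Z_j$, $j\le3$, only if $\chi$ has
order $q_j$. It meets $Z_4$ only if the order of $\chi$ divides $q_4q_5$. It
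meets $Z_5$ only if $\chi_1+s\chi_2\neq0$ for all $s\in S$.

If $\chi$ has order $q_j$ and $\chi_1,\chi_2\ne0$, there is exactly one $j$-slope
$\sigma$ with $\chi_1+\sigma\chi_2=0$, which we call the slope of $\chi$. Some
$s\in S$ is congruent to $\sigma$ modulo $q_j$, so $\Sigma_\chi$ misses $Z_5$.
Thus $\Sigma_\chi\subseteq Z_j$ if $j\le3$, and $\Sigma_\chi\subseteq Z_4$ if
$j=4,5$. Call a $j$-slope \underline{active} at $x$ if it is the slope of some
$\chi$ of order $q_j$ with $F_\chi(x)\ne0$. We prove four facts.

\smallskip\noindent
\underline{1. For every $x$ and $j$, some $j$-slope is active at $x$.}
Otherwise $F_\chi(x)=0$ for all $\chi$ of order $q_j$, and $A_x$ is
equidistributed in $(\ZZ/q_j\ZZ)^2$. But $q_j^2\nmid N$.

\smallskip\noindent
\underline{2. For $j=1,2,3$, the set of active $j$-slopes has period $q_jw_j$.}
On $Z_j$ we have $q_j\inner\xi{w_j}\in\ZZ$, so this follows from Lemma
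\ref{lm:synthesis}.

\smallskip\noindent
\underline{3. For $j=4,5$, the $j$-slope $1$ is active at some point of $K\ZZ^2$.}
Put $L'=Lq_4q_5/q_j$. Let $\chi$ have order $q_j$ and a slope other than $1$.
Then $\gamma(\chi_1+\chi_2)$ takes all values in $q_j^{-1}\ZZ/\ZZ$. The
definition of $\PP_4$ now shows that $\Sigma_\chi\subseteq Z(q_jw,L')$. By Lemma
\ref{lm:synthesis},
\[
\sum_{i=0}^{L'-1}F_\chi(iq_jK,0)=0 .
\]
If the slope $1$ were active at none of these $L'$ points, the same would hold
for all $\chi$ of order $q_j$. The $L'N$ points of the corresponding fibers would
then be equidistributed in $(\ZZ/q_j\ZZ)^2$. But $q_j^2\nmid L'N$.

\smallskip\noindent
\underline{4. Conflicting slopes are never active at the same point.}
Suppose they are both active at $x$, and let $s\in S$ correspond to the conflict.
For $z\in\ZZ/N\ZZ$ let $n(z)$ be the number of $g\in A_x$ with
$g_2-sg_1\equiv z$. This function has mean $1$. Its Fourier coefficients are the
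$F_\chi(x)$ with $\chi_1+s\chi_2=0$, and for these $\Sigma_\chi$ misses $Z_5$.
Hence
\[
n=1+n_0+n_1+n_2+n_3+n_4,
\]
where the $n_i$ are real, have mean zero, and have the periods
$q_0,q_1,q_2,q_3,q_4q_5$ respectively. By assumption two of them are not
identically zero.

The residues of $z$ modulo the five periods can be varied independently. So all
values of $n_i$ are congruent modulo $1$ to one number $\gamma_i$. As $n_i$ has
mean zero, $\gamma_i$ is rational, with denominator dividing the $i$-th period.
The periods are coprime and $\sum\gamma_i\in\ZZ$, so every $n_i$ is
integer-valued. Thus two of the $n_i$ have minimum at most $-1$, and the others
have minimum at most $0$. This gives $\min n\le-1$, which is absurd.

\smallskip
Let $\Phi(A_x)$ be the triple coded by the least $0$-slope active at $x$. It is
admissible and depends only on the fiber. By 1 and 4, its $j$-th symbol is the
one coded by any active $j$-slope. By 2, the $j$-th symbol of $\Phi(A_{Kx})$
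depends only on $x_j$, and we call it $f_j(x_j)$. By 3 and 4, the clock of $f_1$
takes the values $0$ and $1$.
\Qed

\section{A zonotope that enforces a system}\label{sec:zonotope}

Fix a system of $m$ families in $\ZZ^r$, with $r$ even, and put $d=r+2m$. We
write
\[
\RR^d=U\oplus E_1\oplus\dots\oplus E_m,
\]
where $U=\RR^r$ and $E_j$ is a coordinate plane with basis $a_j,b_j$. A point is
written $(x,s,t)=x+\sum(s_ja_j+t_jb_j)$, and a frequency is written
$\zeta=(\xi,\alpha,\beta)$. For $y\in\RR^{2m}$, the \underline{slice} of
$\Lambda$ at $y$ is the projection to $U$, with multiplicities, of the part of
$\Lambda$ in the slab
\[
\Omega_y=U\times\bigl(y-[0,1)^{2m}\bigr).
\]

\begin{theorem}\label{th:zonotope}
From the system one can compute a $d$-dimensional zonotope $P$, with generators
in $\ZZ^d$, such that the following hold for $k=|P|/N$.
\begin{itemize}
\item[(a)] If the system has a strong solution, then $P$ tiles at level $k$ with
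a subset of $\ZZ^d$.
\item[(b)] The level of every multiple tiling by $P$ is an integer multiple of
$k$.
\item[(c)] If $P+\Lambda$ is a tiling at level $k$, then for almost every $y$ the
slice of $\Lambda$ at $y$ is a translate of a weak solution.
\end{itemize}
\end{theorem}

The zonotope has a core in $U$ and one block of generators for each family. A
block consists of a hexagon in $E_j$ and of segments along the progressions,
tilted in the direction $a_j$. The segments alone would impose the progressions
only in tilted form. The hexagon removes the tilt, by forcing $\alpha_j$ to be
an integer at the frequencies that matter.

\subsection{The core}

The core has to supply a large stock of flags.

\begin{lemma}\label{lm:core}
Let $r$ be even and let $Y\subset\ZZ^r\setminus\{0\}$ be finite. One can compute
a finite set $Q\subset\ZZ^r\setminus\{0\}$, spanning $\RR^r$, such that for each
$\xi\in\RR^r\setminus\ZZ^r$ there are signs $\varepsilon:Y\to\{\pm1\}$ with the
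following property. Let $\theta$ be any real number if $2\xi\notin\ZZ^r$, and any
integer if $2\xi\in\ZZ^r$. Then there is a linear functional $\ell$ such that
\begin{itemize}
\item[(i)] $\sgn\ell(u)=\varepsilon(u)$ for all $u\in Y$;
\item[(ii)] exactly $r-1$ vectors $v\in Q$ have $\ell(v)=0$; they are linearly
independent and all satisfy $\inner\xi v\notin\ZZ$;
\item[(iii)] $\theta+\sum_{v\in Q}\sgn\ell(v)\,\inner\xi v\notin\ZZ$.
\end{itemize}
\end{lemma}
\Proof{Lemma \ref{lm:core}}
For $l=1,\dots,r$ choose $z_{l,1},\dots,z_{l,r-1}\in\ZZ^r$ spanning a hyperplane
which contains neither $e_l$, nor a vector of $Y$, nor any $z_{l',c}$ with
$l'\ne l$. A generic choice will do. Put $I=\{1,2,3,4,7,8,11\}$ and
\[
Q=\{Rz_{l,c}+ie_l:\ 1\le l\le r,\ 1\le c\le r-1,\ i\in I\},
\]
where $R$ is a large even integer.

Given $l$ and $i_1,\dots,i_{r-1}\in I$, define $\ell$ by $\ell(e_l)=1$ and
$\ell(z_{l,c})=-i_c/R$. Then $\ell(Rz_{l,c}+ie_l)=i-i_c$. We take $R$ so large
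that on the remaining vectors of $Q$, and on $Y$, the sign of $\ell$ is non-zero
and does not depend on $i_1,\dots,i_{r-1}$. So $l$ determines signs $\varepsilon$
for which (i) holds. The vectors of $Q$ in the kernel of $\ell$ are the
independent vectors $v_c=Rz_{l,c}+i_ce_l$.

If $2\xi\in\ZZ^r$, choose $l$ with $\xi_l\notin\ZZ$ and take all $i_c=1$. Then
$\inner\xi{v_c}\equiv1/2\pmod1$. The sum of all vectors of $Q$ is in $2\ZZ^r$,
and signs do not matter modulo $1$. So the number in (iii) is congruent to
$(r-1)/2$, which is not an integer.

If $2\xi\notin\ZZ^r$, choose $l$ with $2\xi_l\notin\ZZ$. For $c\ge2$ choose
$i_c\in\{1,2\}$ so that $\inner\xi{v_c}\notin\ZZ$. Put
$x_i=\inner\xi{Rz_{l,1}}+i\xi_l\in\RR/\ZZ$ and $I'=\{i\in I:x_i\ne0\}$. Every
$i_1\in I'$ gives (ii). Suppose that (iii) fails for all of them. Subtracting the
expressions for two consecutive elements $i<i'$ of $I'$, we get $x_i+x_{i'}=0$.
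So all the $x_i$ lie in a set $\{0,x,-x\}$. Two of $x_1,\dots,x_4$ then coincide,
which forces $3\xi_l\in\ZZ$. Hence $x_4=x_7$ and $x_8=x_{11}$. One of these two
values is non-zero, and it follows that $2x=0$. But then
$2\xi_l\equiv2(x_2-x_1)=0$, a contradiction.
\Qed

\subsection{The zonotope and its tilings by integer vectors}

Enlarge each family to
\[
\PP_j^+=\{(\pm u,n),\ (\pm2u,n),\ (\pm4u,(N-5)n):\ (u,n)\in\PP_j\}.
\]
The vectors that occur in $\PP_j^+$ are distinct. Let $Y$ consist of these
vectors and of their non-zero differences, for all $j$, and let $Q\subset U$ be
given by Lemma \ref{lm:core}. The generators of $P$ are the vectors of $Q$ and,
for each $j$, the \underline{block} made up of
\begin{itemize}
\item the \underline{hexagon} generators
$g_j=a_j+b_j$, \ $h_j=(N-2)a_j+(N-1)b_j$, \ and $b_j$;
\item the \underline{struts} $n(u+a_j)$, for $(u,n)\in\PP_j^+$.
\end{itemize}
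The vectors $a_j,g_j,h_j,b_j$ are in angular order in $E_j$. By the symmetry of
$\PP_j^+$, the struts of block $j$ add up to $M_ja_j$, where
\begin{equation}\label{M}
M_j=2(N-3)\sum_{(u,n)\in\PP_j}n .
\end{equation}

\Proof{Theorem \ref{th:zonotope}(a)}
Let $\one_A=1/N+\sum\phi_j$ be a strong solution, and put
\[
\Lambda=\{(x,s,t)\in\ZZ^d:\ x+(t_1+\dots+t_m)o\in A\}.
\]
Then $\delta_\Lambda=N^{-1}\delta_{\ZZ^d}+\sum\nu_j$, where
$\nu_j(x,s,t)=\phi_j(x+(t_1+\dots+t_m)o)$. A zonotope is paved by parallelepipeds
whose edges are generators, and each of these tiles with a sublattice of $\ZZ^d$.
Hence $\one_P*\delta_{\ZZ^d}=|P|$. It remains to show that $\one_P*\nu_j=0$.

The hexagon generated by $g_j,h_j,b_j$ tiles $E_j$ at level $1$ with the lattice
generated by $g_j+h_j$ and $h_j+b_j$, which is $\ZZ a_j+\ZZ Nb_j$. Since
$\pi_{o,N}*\phi_j=0$, the function $\nu_j$ is invariant under this lattice, and
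its sum over $N$ consecutive steps $b_j$ is zero. So the area measure of the
hexagon annihilates $\nu_j$. Let $P'$ be the zonotope $P$ without the struts of
block $j$. It is the Cartesian product of the hexagon and a zonotope in the
remaining coordinates. Thus $\one_{P'}*\nu_j=0$.

If $(u,n)\in\PP_j$, then $\phi_j$ has period $nu$. As $n$ is odd, it follows that
$\pi_{u,n}*\phi_j=0$ for all $(u,n)\in\PP_j^+$ as well. Hence
$\pi_{u+a_j,n}*\nu_j=0$, and so arc-length on each strut of block $j$ annihilates
$\nu_j$.

Now add these struts to $P'$ one at a time. Adding a segment $[0,v]$ to a convex
polytope adds the prisms swept out by the facets that face the direction $v$.
The indicator function of such a prism has arc-length on $[0,v]$ as a convolution
factor. Therefore $\one_P*\nu_j=\one_{P'}*\nu_j=0$.
\Qed

\subsection{The spectrum of an arbitrary tiling}

The first lemma concerns conditions of the kind found by Bolle \cite{Bo}, for
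the octagon which is the projection of a block to its plane.

\begin{lemma}\label{lm:octagon}
Let $N$ be odd, let $M$ be a multiple of $N-3$, and let $\alpha,\beta\in\RR/\ZZ$
satisfy
\begin{itemize}
\item[(O1)] $(N-1+M)\alpha+N\beta=0$;
\item[(O2)] $M\alpha=0$ \ or \ $(N-1)\alpha+(N+1)\beta=0$;
\item[(O3)] $(N-2)\alpha+(N-1)\beta=0$ \ or \ $(M+1)\alpha=0$.
\end{itemize}
Then $\alpha=0$ and $N\beta=0$.
\end{lemma}
\Proof{Lemma \ref{lm:octagon}}
By (O1) it suffices to prove $\alpha=0$. Using (O1), condition (O2) says that
$M\alpha=0$ or $\beta=M\alpha$, and (O3) says that $\beta=-(M+1)\alpha$ or
$(M+1)\alpha=0$.

Suppose that $M\alpha=0$. Then (O3) gives $\alpha=0$ or $\beta=-\alpha$, and in
the latter case (O1) gives $\alpha=0$.

Suppose that $\beta=M\alpha$. If $(M+1)\alpha=0$, then (O1) gives $2\alpha=0$.
Otherwise $2M\alpha=-\alpha$, and twice (O1) gives $(N-3)\alpha=0$. Since $N-3$
is even and divides $M$, we have $M\alpha=0$ in both cases, and the previous
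paragraph applies.
\Qed

A \underline{selection} is a choice, for each $j$, of a progression
$(u_j,n_j)\in\PP_j$ and of a vector $u_j^*\in\{2u_j,4u_j\}$.

\begin{lemma}\label{lm:spectrum}
Let $P+\Lambda$ be a multiple tiling, and fix a selection. Every
$\zeta=(\xi,\alpha,\beta)\in\spec\delta_\Lambda$ satisfies $\zeta=0$, or
$\xi\in\ZZ^r\setminus\{0\}$, or, for some $j$, one of
\begin{equation}\label{alternatives}
\beta_j\in\ZZ',\qquad \inner\zeta{u_j^*+a_j}\in\ZZ',\qquad \xi\in Z(u_j,n_j).
\end{equation}
\end{lemma}
\Proof{Lemma \ref{lm:spectrum}}
Suppose that $\zeta$ satisfies none of these. We build a flag that contradicts
Lemma \ref{lm:flag}. Call a step $\tau$ good if $\inner\zeta\tau\notin\ZZ$.

Let $J$ be the set of $j$ with $\alpha_j\in\ZZ$ and $N\beta_j\in\ZZ$. By
\eqref{M} and Lemma \ref{lm:octagon}, for each $j\notin J$ one of (O1)--(O3) fails
for $\alpha_j,\beta_j,M_j$. Let $J_1$ be the set of $j\notin J$ for which (O1)
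fails. We shall put $b_j$ in $V_0$ for all $j\in J_1$. Once the flag contains $U$,
the planes $E_j$, $j\notin J$, can be added one after the other by good steps, as
follows.
\begin{itemize}
\item If $j\in J_1$, add $a_j$. The step is $g_j+h_j+M_ja_j=(N-1+M_j)a_j+Nb_j$.
\item Otherwise, if (O2) fails, add $a_j$ and then $b_j$. The steps are $M_ja_j$
and $g_j+h_j+b_j=(N-1)a_j+(N+1)b_j$.
\item Otherwise (O3) fails. Add $h_j$ and then $a_j$. The steps are $h_j$ and
$M_ja_j+g_j-b_j=(M_j+1)a_j$.
\end{itemize}
It remains to find a subspace $V_0$ with $\ft{\mu_{V_0}}(\zeta)\ne0$, from which
good steps lead to
\[
V=U+\sum_{j\in J}E_j+\sum_{j\in J_1}\RR b_j .
\]

\noindent\underline{Case 1:} $\xi=0$.
For $j\in J$ the integer $\alpha_j=\inner\zeta{u_j^*+a_j}$ must be $0$. Let $V_0$
be spanned by $U$, the $a_j$ with $j\in J$, the $b_j$ with $j\in J$ and
$\beta_j=0$, and the $b_j$ with $j\in J_1$. Then $P_{V_0}$ is the product of a
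zonotope orthogonal to $\zeta$ and the segments $[0,b_j]$, $j\in J_1$. As
$\beta_j\notin\ZZ'$, we have $\ft{\mu_{V_0}}(\zeta)\ne0$.

To reach $V$ we add the $b_j$ with $j\in J$ and $\beta_j\ne0$. The step is
$g_j+h_j+b_j$. Its inner product with $\zeta$ is congruent to $\beta_j$, so it is
good. The whole flag has at least one step, since otherwise $\zeta=0$.

\smallskip\noindent\underline{Case 2:} $\xi\notin\ZZ^r$.
For each $j\in J$ we choose a strut $k_j$ of block $j$ with
$\inner\zeta{k_j}\notin\ZZ'$. If $\inner\xi{u_j^*}\in\ZZ$, then
$\inner\zeta{u_j^*+a_j}$ is an integer and hence is $0$. We then take the strut
parallel to $u_j^*+a_j$. If not, then $\inner\xi{u_j}\notin\ZZ$, and
$\xi\notin Z(u_j,n_j)$ gives $n_j\inner\xi{u_j}\notin\ZZ$. We then take
$n_j(u_j+a_j)$. Note that $\inner\zeta{k_j}=0$ whenever $2\xi\in\ZZ^r$. Define
$u_j'$ by requiring that $k_j$ be parallel to $u_j'+a_j$.

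With the signs $\varepsilon$ of Lemma \ref{lm:core}, put
\[
\theta=\sum_{j\in J}\Bigl(-\varepsilon(u_j')\inner\zeta{g_j+h_j}
+\sum_{(u,n)\in\PP_j^+,\ u\ne u_j'}\varepsilon(u-u_j')\inner\zeta{n(u+a_j)}\Bigr).
\]
We check that $\theta\in\ZZ$ when $2\xi\in\ZZ^r$. For $j\in J$ the number
$\inner\zeta{g_j+h_j}=(N-1)\alpha_j+N\beta_j$ is an integer. The terms of the inner
sum are in $\frac12\ZZ$, so their signs do not matter modulo $1$. Without the
signs, the inner sum equals $M_j\alpha_j-\inner\zeta{k_j}=M_j\alpha_j\in\ZZ$.

Lemma \ref{lm:core} therefore provides a functional $\ell$ on $U$. Extend it to
$V$ by $\ell(b_j)=0$ for $j\in J\cup J_1$ and $\ell(a_j)=-\ell(u_j')$ for $j\in J$.
Let $V_0$ be its kernel. The generators in $V$ are those of $Q$, those of the
blocks $j\in J$, and the $b_j$ with $j\in J_1$. For $j\in J$, by (i), the sign of
$\ell$ is $-\varepsilon(u_j')$ on $g_j$ and $h_j$, and is $\varepsilon(u-u_j')$ on
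a strut $n(u+a_j)\ne k_j$.

So the generators in $V_0$ are the $r-1$ vectors in (ii), the $k_j$ with $j\in J$,
and the $b_j$ with $j\in J\cup J_1$. They form a basis of $V_0$, and none has its
inner product with $\zeta$ in $\ZZ'$. Thus $P_{V_0}$ is a parallelepiped and
$\ft{\mu_{V_0}}(\zeta)\ne0$. The inner product of $\zeta$ with the step from $V_0$
to $V$ is the number in (iii), so this step is good.
\Qed

\subsection{Slices}

\Proof{Theorem \ref{th:zonotope}(b),(c)}
Let $P+\Lambda$ be a multiple tiling, and let $\rho$ be the density of $\Lambda$.
Fix a selection. Let $\mu_D$ be the uniform probability measure on the
parallelepiped with the $2m$ edges $u_j^*+a_j$ and $b_j$, and let $\mu_B$ be that
on the unit cube of $U$. Let
\begin{equation}\label{F}
F=\pi_{u_1,n_1}*\dots*\pi_{u_m,n_m},\qquad\text{or, if all $u_j=o$, also}\qquad
F=\pi_{o,N}.
\end{equation}
In both cases $\ft F$ vanishes on every $Z(u_j,n_j)$. So the Fourier Transform of
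$F*\mu_D$ vanishes wherever one of the conditions \eqref{alternatives} holds. The
conditions in Lemma \ref{lm:spectrum} describe a locally finite union of affine
subspaces. Lemma \ref{lm:synthesis} now gives, for $e\in\ZZ^r$ and $v\in\RR^d$,
\begin{equation}\label{two}
(\delta_e-\delta_0)*F*\mu_D*\delta_\Lambda=0,\qquad
(\delta_v-\delta_0)*\mu_B*F*\mu_D*\delta_\Lambda=0 .
\end{equation}
The second equation says that $\mu_B*F*\mu_D*\delta_\Lambda$ is a constant. This
constant is $\rho\|F\|$, where $\|F\|$ is the mass of $F$.

We have $\mu_D*\delta_\Lambda=\int\nu_y\otimes\delta_y\,dy$, where, for
$y=(y',y'')\in\RR^m\times\RR^m$,
\[
\nu_y=\sum_{(x,s,t)\in\Lambda\cap\Omega_y}\delta_{x+\sum_j(y_j'-s_j)u_j^*} .
\]
Hence \eqref{two} shows that for almost every $y$, and for all the finitely many
selections and choices of $F$,
\begin{equation}\label{periodic}
F*\nu_y\text{ is $\ZZ^r$-periodic, with mass $\rho\|F\|$ in each period.}
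\end{equation}
Fix such a $y$. Taking $F=\pi_{o,N}$ we see that $\rho N$ is an integer. The level
is $\rho|P|=\rho Nk$, which proves (b).

Assume now that the level is $k$, so that $\rho N=1$. When all $u_j=o$,
\eqref{periodic} says that $\pi_{o,N}*\nu_y$ is the counting measure of one coset
of $\ZZ^r$. So $\nu_y$ is supported on that coset. For any two points $(x,s,t)$
and $(\bar x,\bar s,\bar t)$ of $\Lambda\cap\Omega_y$ we get
\[
x-\bar x-\sum_j(s_j-\bar s_j)u_j^*\in\ZZ^r
\qquad\text{for all choices }u_j^*\in\{2o,4o\}.
\]
Change one $u_j^*$ and subtract. As $o$ is primitive, we find
$s_j-\bar s_j\in\frac12\ZZ$, and then $x-\bar x\in\ZZ^r$.

After translating $\Lambda$ along $U$, the slice at $y$ is thus a multiset
$A\subseteq\ZZ^r$. On $\Lambda\cap\Omega_y$ we have $s=s^0-\epsilon/2$, with a
fixed $s^0$ and with $\epsilon\in\{0,1\}^m$. Let $A^\epsilon$ be the part of $A$
that comes from a given $\epsilon$.

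Consider any selection, and write $u_j^*=2\eta_ju_j$ with $\eta\in\{1,2\}^m$. Then
$\nu_y$ is a translate of
\[
\nu^\eta=\sum_\epsilon\delta_{\sum_j\epsilon_j\eta_ju_j}*\delta_{A^\epsilon}.
\]
For $\epsilon_j=0$ and for $\epsilon_j=1$ we have the identity
\[
(\delta_0+\delta_{-u_j})*\delta_{\epsilon_ju_j}
-\delta_{-u_j}*\delta_{2\epsilon_ju_j}=\delta_0 .
\]
Convolving these identities over $j$, we express
$\delta_A=\sum\delta_{A^\epsilon}$ as a linear combination of translates of the
$\nu^\eta$, with coefficients that add up to $1$. So \eqref{periodic} holds for
$\delta_A$ in place of $\nu_y$. That is,
\[
F*\delta_A=\frac{\|F\|}N\,\delta_{\ZZ^r}\qquad\text{for every $F$ in \eqref{F}.}
\]
In particular $\pi_{o,N}*\delta_A=\delta_{\ZZ^r}$, and $A$ is a set. If
$\xi\notin\ZZ^r\cup\bigcup Z_j$, we can select $(u_j,n_j)\in\PP_j$ with
$\xi\notin Z(u_j,n_j)$ for every $j$. The first $F$ in \eqref{F} then has
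$\ft F(\xi)\neq0$, so $\xi\notin\spec\delta_A$. Hence $A$ is a weak solution.
\Qed

\section{Application to tilings by convex polytopes}\label{sec:application}

Let $W$ be a non-empty set of Wang tiles. Theorems \ref{th:encoding} and
\ref{th:zonotope} give a zonotope in dimension $4+2\cdot6=16$. For $d\ge16$ let
$P_W\subset\RR^d$ be its product with $[0,1]^{d-16}$, and put $k_W=|P_W|/N$.

Part (a) of Theorem \ref{th:zonotope} passes to $P_W$ on taking the product of the
set of translates with $\ZZ^{d-16}$. Conversely, a tiling by $P_W$ induces a tiling
of the same level on almost every translate of $\RR^{16}$. So (b) and (c) hold for
$P_W$ too, with the slabs $\Omega_y=\RR^4\times(y-[0,1)^{d-4})$. Combining this with
Theorems \ref{th:puzzle} and \ref{th:encoding}, we get
\begin{equation}\label{equivalence}
P_W\text{ tiles $\RR^d$ at level }k_W\iff W\text{ tiles the plane.}
\end{equation}

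\begin{theorem}\label{th:main}
For every $d\ge16$ there are a convex polytope $P\subset\RR^d$, in fact a zonotope
with integer vertices, and a positive integer $k$, such that
\begin{itemize}
\item[(i)] $P$ tiles $\RR^d$ at level $k$ with a subset of $\ZZ^d$;
\item[(ii)] the level of every multiple tiling by $P$ is a multiple of $k$;
\item[(iii)] $P$ does not tile at level $k$ with any quasi-periodic multiset in
$\RR^d$.
\end{itemize}
\end{theorem}
\Proof{Theorem \ref{th:main}}
Let $W$ consist of one tile with all sides of the same color, and take $P=P_W$ and
$k=k_W$. Only (iii) remains to be proved. A slice of a quasi-periodic multiset need
not be periodic, so we shall pass to a limit of dilates.

Suppose that $P+\Lambda$ is a tiling at level $k$, where
$\Lambda=\bigcup_i(\lambda_i+\Gamma_i)$ is a finite union of translated lattices.
Choose $y$ as in Theorem \ref{th:zonotope}(c), and such that the boundary of
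$\Omega_y$ misses the countable sets $\lambda_i+\QQ\Gamma_i$. After a translation
along $\RR^4$, the slice at $y$ is a weak solution $A\subseteq\ZZ^4$. Let
$f_1,f_2,f_3$ be the solution of the puzzle given by Theorem \ref{th:encoding}(b).

In the torus $\prod_i(\RR^d/\Gamma_i)^2$ consider the point $\Theta$ all of whose
components are $(Ke_1,Ke_2)$. The closure $G$ of $\ZZ\Theta$ is isomorphic to the
product of a torus and a finite group, so its points of finite order are dense.
The closure of $(1+35\ZZ)\Theta$ is a coset of a closed subgroup of finite index,
so it is open in $G$. Hence there are integers $c_n\equiv1\pmod{35}$ such that
$c_n\Theta$ converges to a point of finite order.

It follows that for each $x\in\ZZ^2\subset\RR^d$ the points $c_nKx$ converge in
$\RR^d/\Gamma_i$ to $\theta_i(x)$, where $\theta_i$ is a homomorphism with finite
image. The multisets $\Lambda-c_nKx$ converge locally to
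\[
\Lambda_x=\bigcup_i\bigl(\lambda_i-\theta_i(x)+\Gamma_i\bigr),
\]
which depends periodically on $x$ and has no point on the boundary of $\Omega_y$.
So their slices $A-c_nKx$ converge to the slice of $\Lambda_x$. These slices lie in
$\ZZ^4$. Therefore the fiber $A_{c_nKx}$ is the same for all large $n$, and its
eventual value is a periodic function of $x$.

Apply $\Phi$. The limits $f_j^*(x)=\lim_nf_j(c_nx)$, $x\in\ZZ$, exist and are
periodic. Their triples are admissible. The clock of $f_1^*$ equals that of $f_1$,
since $c_n\equiv1\pmod{35}$. So $f_1^*,f_2^*,f_3^*$ is a periodic solution of the
puzzle, contrary to Theorem \ref{th:puzzle}.
\Qed

\begin{theorem}\label{th:undec}
Fix $d\ge16$. There is no algorithm which, given finitely many vectors of $\ZZ^d$
and a positive integer $k$, decides whether the zonotope generated by these vectors
tiles $\RR^d$ by translation at level $k$.
\end{theorem}
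\Proof{Theorem \ref{th:undec}}
The generators of $P_W$ and the rational number $k_W$ can be computed from $W$. If
$k_W$ is not an integer then, by \eqref{equivalence}, $W$ does not tile the plane.
If it is, such an algorithm would decide whether $W$ tiles the plane, again by
\eqref{equivalence}. This contradicts Berger's theorem.
\Qed

\noindent{\bf Remarks.}\\
1. Following Zong \cite{Z}, let $\tau(P)$ be the least level at which $P$ tiles by
translation, and $\tau^*(P)$ the least level at which it tiles with a lattice. By
the Venkov--McMullen theorem, $\tau(P)=1$ implies $\tau^*(P)=1$ for convex $P$. The
polytope of Theorem \ref{th:main} has
\[
\tau(P)=k<2k\le\tau^*(P)\le Nk,
\]
the last inequality because it tiles with $\ZZ^d$. By Theorem \ref{th:zonotope}(b)
and \eqref{equivalence}, the function $\tau$ is not computable on integer zonotopes
in $\RR^{16}$.\\
2. Our zonotopes are two-flat, as Theorem \ref{th:twoflat} requires. The generators
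of block $j$ lie in $U+E_j$, and all other generators are orthogonal to $E_j$.\\
3. In the plane, a convex polygon that tiles at level $k$ does so periodically
\cite{L}. So the least dimension in which Theorem \ref{th:main} holds lies between
$3$ and $16$, and we do not know its value. Our levels are very large, and we also
do not know whether a convex polytope can be aperiodic at a small level such as $2$.

\end{document}
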